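\documentclass[12pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{qst}{Question}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\La}{\Lambda}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\sHom}{\mathcal{H}om}
\newcommand{\SSi}{SS^{\infty}}
\newcommand{\st}{\operatorname{st}}
\newcommand{\tr}{\operatorname{tr}}
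\newcommand{\ori}{\mathrm{or}}
\newcommand{\Spf}{\mathrm{Sp}^{\mathrm{fin}}}

\begin{document}

\title{Topological rigidity of Lagrangian projective spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

This paper determines the homeomorphism type of the monotone Lagrangians
in $\C P^n$ whose minimal Maslov number is as large as possible. Biran and
Cornea conjectured in \cite[\S1.2.5]{BC} that a Lagrangian
$L\subset \C P^n$ with $2H_1(L;\Z)=0$ has to be homeomorphic to $\R P^n$.
We prove this conjecture in all dimensions. Floer homology was already
known to determine the homotopy type of such an $L$. We will see that the
Lagrangian condition also forces the vanishing of all the surgery
invariants which distinguish $\R P^n$ from the other topological manifolds
in its homotopy type.

\subsection{Setting}
Lagrangians are assumed to be closed and connected, and lines in $\C P^n$
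have area $1$. If $L\subset\C P^n$ is monotone, its minimal Maslov number
satisfies $N_L\le n+1$ \cite{Sei}, with equality for $\R P^n$. A
Lagrangian with $2H_1(L;\Z)=0$ is automatically monotone with $N_L=n+1$
\cite[\S6.1]{BC}. We put $N=n+1$ and let the group $\Pi=\{\pm1\}$ act on
$\R^N$ and $\C^N$ by scalars.

\subsubsection{Legendrian lifts}\label{sb:lift}
Let $L\subset \C P^n$ be monotone with $N_L=n+1$ and $n\geq2$. By a
theorem of Konstantinov and Smith \cite{KoS}, $L$ is homotopy equivalent
to $\R P^n$. The Hopf bundle $S^{2n+1}\to\C P^n$ is flat over $L$. A disk
of Maslov index $n+1$ has area $1/2$, so the holonomy along its boundary
is $-1$. Hence a horizontal leaf $\La\subset S^{2n+1}$ over $L$ is a
Legendrian homotopy sphere with
\begin{equation}\label{eq:lift}
 -\La=\La,\qquad \La/\Pi=L,\qquad
 e^{i\theta}\La\cap\La=\emptyset\quad\text{for }0<\theta<\pi .
\end{equation}
We call $\La$ a \emph{Legendrian lift} of $L$.

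\subsubsection{Sparse Legendrians}
For a closed connected Legendrian $\La\subset S^{2n+1}$ let $HW^*(\La)$ be
the wrapped Floer cohomology, over $\Z$, of a linking disk of $\La$ in
$\C^N$ stopped at $\La$ (see \cite{GPS1}). It depends only on the
Legendrian isotopy class of $\La$.

\begin{dfn}
We say that $\La$ is \emph{sparse} if $HW^0(\La)=\Z$ and $HW^k(\La)=0$ for
all the other degrees $k>1-n$.
\end{dfn}

The standard Legendrian sphere is sparse, see Example~\ref{ex:unknot}.

\subsection{Main results}

\subsubsection{Lagrangian rigidity}

\begin{thm}\label{thm:main}
Every monotone Lagrangian $L\subset\C P^n$ with $N_L=n+1$ is homeomorphic
to $\R P^n$. In particular, this holds for every Lagrangian
$L\subset\C P^n$ with $2H_1(L;\Z)=0$.
\end{thm}

\begin{rem}
\begin{enumerate}[a.]
\item The $\Z_2$-cohomology groups of these Lagrangians were computed by
Seidel \cite{Sei}, and the ring structure by Biran \cite{Bir} and
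Biran--Cornea \cite{BC}. Damian \cite{Dam} identified the universal cover
when $n$ is odd and $2H_1(L;\Z)=0$. The strongest earlier result is the
determination of the homotopy type in \cite{KoS}, which we use. It implies
the theorem for $n\le 4$, so the new cases are $n\ge5$.
\item For $n\ge 5$ the homotopy type does not in general suffice, even
among smooth manifolds. If $n\equiv3\pmod 4$ there are infinitely many
pairwise non-homeomorphic smooth manifolds homotopy equivalent to
$\R P^n$, distinguished by the Browder--Livesay invariant. If
$n\equiv 1\pmod 4$ there are examples, such as quotients of Brieskorn
spheres, which are detected by Kervaire invariants. See \cite{LdM} and
\cite[\S14D]{Wal}.
\item The closest earlier results on surgery invariants of Lagrangians
concern the exact case. Abouzaid, \'Alvarez-Gavela, Courte and Kragh
\cite{AACK} proved that the smooth normal invariant of a closed exact
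Lagrangian in a cotangent bundle has order at most two. Our Lagrangians
are not exact, and the normal invariants we have to exclude are all
$2$-primary.
\item Biran and Cornea also raised stronger forms of the conjecture, with
diffeomorphism or symplectic isotopy in place of homeomorphism. These are
not decided here.
\end{enumerate}
\end{rem}

\begin{cor}\label{cor:real}
The fixed point set of an anti-symplectic involution of $\C P^n$ is either
empty or homeomorphic to $\R P^n$.
\end{cor}

To see this, let $L$ be a component of the fixed point set. A disk $u$
with boundary on $L$ and its mirror image form a sphere of some degree
$d$, and then $\omega(u)=d/2$ and $\mu(u)=(n+1)d$. Thus $L$ is monotone
and $n+1$ divides $N_L$, so Theorem~\ref{thm:main} applies. By the Smith
inequality there is at most one component.

\subsubsection{Legendrian rigidity}
Theorem~\ref{thm:main} is obtained by combining the next two statements.

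\begin{thm}\label{thm:sparse}
Let $n\ge5$ and let $L\subset \C P^n$ be monotone with $N_L=n+1$. Then the
Legendrian lifts of $L$ are sparse.
\end{thm}

\begin{thm}\label{thm:leg}
Let $n\ge5$ and let $\La\subset S^{2n+1}$ be a sparse Legendrian homotopy
sphere with $-\La=\La$. Then $\La/\Pi$ is homeomorphic to $\R P^n$.
\end{thm}

Notice that sparseness does not involve the antipodal map. We therefore
also get:

\begin{cor}
Let $n\geq 5$. If $\La\subset S^{2n+1}$ is Legendrian isotopic to the
standard sphere and $-\La=\La$, then the involution $-1$ of $\La$ is
topologically conjugate to the antipodal map of $S^n$. No symmetry is
required of the isotopy.
\end{cor}

\subsubsection{Methods of proof}
Suppose that $\La$ bounded a $\Pi$-invariant disk in $\C^N$. Removing a
neighborhood of the fixed point and passing to the quotient would give an
$h$-cobordism from $\La/\Pi$ to $\R P^n$. We construct an algebraic
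substitute for this disk.

Sparseness produces a sheaf $F$ on $\R^N$, microsupported on $\La$, whose
endomorphism complex is $\Z$. The sheaf $\sHom(F,F)$ with its trace form
behaves like a filling of $\La$ with the cohomology of a disk. This is a
local form of Sabloff duality \cite{Sab, EES, KL}. However, the trace form
is only symmetric, and surgery theory requires quadratic forms. For
matrices, the form $\tr(a)\tr(b)-\tr(ab)$ has a quadratic refinement,
namely the trace of $a\wedge a$. We prove an analogue for every sheaf
which lifts to the sphere spectrum, and we show that $F$ has such a lift
because it has no higher self-extensions. Smith theory then lets us make
the lift equivariant and modify it so that it has rank one at the origin.
The outcome is a quadratic null-cobordism of Ranicki's structure invariant
of $\La/\Pi$. The only remaining obstruction is a signature, and it
vanishes.

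\subsection{Structure of the paper}
In \S\ref{sec:sheaves} we fix conventions and state
Theorem~\ref{thm:A}, which describes the sheaves attached to a sparse
Legendrian. It is proved in \S\ref{sec:proofA}. Section~\ref{sec:tools}
contains the facts about symmetric and quadratic forms that are needed to
exploit these sheaves. The theorems of the introduction are proved in
\S\ref{sec:proofs}, and \S\ref{sec:open} lists two questions.

\section{Sheaves associated to sparse Legendrians}\label{sec:sheaves}

From here until \S\ref{sb:pf-main} we assume $n\ge5$.

\subsection{Preliminaries}

\subsubsection{Constructible sheaves}
We work in stable $\infty$-categories. All functors are derived, $\Hom$
denotes a complex or a spectrum, and equivariant objects are homotopy
fixed points. Complexes are graded cohomologically. Unless stated
otherwise, sheaves take values in unbounded complexes of abelian groups.
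We write $\bS$ for the sphere spectrum and $\Spf$ for the category of
finite spectra.

A sheaf on a real analytic (respectively PL) manifold $Y$ is
\emph{constructible} if it has perfect stalks and is constant on the open
simplices of a subanalytic (respectively PL) triangulation. The same
definition applies to sheaves of spectra, with finite stalks. For a fixed
triangulation these sheaves are the functors on the poset of simplices,
the value at $\sigma$ being the sections over the open star $\st\sigma$.
The compactly supported ones are generated under shifts and cones by the
sheaves $\Z_{\st\sigma}$, respectively $\bS_{\st\sigma}$. We put
$F^\vee=\sHom(F,\Z_Y)$, respectively $F^\vee=\sHom(F,\bS_Y)$. The stalks
of $F^\vee$ are finite limits of duals of stalks of $F$. Hence
$F^\vee\otimes\Z=(F\otimes \Z)^\vee$ for a constructible sheaf of spectra.

\subsubsection{Microsupports}
Let $\dim Y=n+1$ and let $f:S^*Y\to Y$ be the cosphere bundle. A closed
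Legendrian $\La\subset S^*Y$ is in \emph{general position} if it is real
analytic, $f|_\La$ is finite-to-one, and $\La$ contains no pair of
opposite covectors. This can always be achieved by a small Legendrian
isotopy: the last two conditions hold on an open dense set of smooth
Legendrians, and analytic Legendrians are dense \cite[Chapter~6]{CE}. A
hypersurface has only two conormal directions at each point. So, in
general position,
\begin{equation}\label{eq:gp}
 \dim\big((\La\times_Y\La)\setminus\text{diagonal}\big)<n .
\end{equation}

We write $\SSi(F)\subset S^*Y$ for the microsupport at infinity \cite{KS}.
If $\SSi(F)\subset\La$, the microstalk $\mu_p(F)$ at $p\in\La$ is constant
up to shift along each component of $\La$. If all the microstalks vanish,
$F$ is locally constant. If they are all shifts of $\Z$, we say that $F$
is \emph{simple along} $\La$. For constructible $F$ and $G$ there is
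Sato's exact triangle \cite[\S4.3, \S4.4]{KS}
\begin{equation}\label{eq:sato}
 F^\vee\otimes G\longrightarrow \sHom(F,G)\longrightarrow
 f_*\big(\mu hom(F,G)|_{S^*Y}\big).
\end{equation}
The third term vanishes if $\SSi(F)\cap \SSi(G)=\emptyset$. If $F=G$ is
simple along $\La$, the third term is $f_*\Z_\La$ and the identity of $F$
is sent to $1$.

\subsection{Relation with wrapped Floer cohomology}
The formula
$$ j(q,\xi)=\frac{q+\langle q,\xi\rangle\xi-i\xi}
 {|q+\langle q,\xi\rangle\xi-i\xi|},\qquad |\xi|=1, $$
defines a $\Pi$-equivariant contactomorphism
$j:S^*\R^N\to S^{2n+1}\setminus\R^N$. For a closed Legendrian
$\La\subset S^*\R^N$ let $\mathcal S(\La)$ be the category of compactly
supported sheaves on $\R^N$ with $\SSi\subset\La$. No finiteness is
imposed on the stalks. The following statement is a combination of
theorems of Ganatra, Pardon and Shende.

\begin{prop}\label{prop:gps}
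Let $\La\subset S^*\R^N$ be a closed connected analytic Legendrian and let
$p\in\La$. The functor $\mu_p$ on $\mathcal S(\La)$ is corepresented by a
compact generator $\mathsf D_\La$. Thus it identifies $\mathcal S(\La)$
with the category of modules over $\mathcal A_\La=\End(\mathsf D_\La)$.
Moreover $H^*(\mathcal A_\La)\cong HW^*(j(\La))$.
\end{prop}

\begin{proof}
Let $B\subset \R^N$ be a closed ball containing $f(\La)$ in its interior.
By \cite[Theorem~1.1]{GPS2}, sheaves with $\SSi\subset\La$ are modules
over the wrapped Fukaya category of the sector $T^*B$ stopped at $\La$.
Linking disks corepresent microstalks and cotangent fibers corepresent
stalks. The convex completion of $T^*B$ is $\C^N$ with the real sphere
$S^n$ as a stop, and the contact boundary of $T^*B$ is included in
$S^{2n+1}$ by $j$, up to contact isotopy. So our category is also the
wrapped category of $\C^N$ stopped at $j(\La)\sqcup S^n$
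\cite[\S1.1]{GPS1}, and the linking disk of $S^n$ is a cotangent fiber
near $\partial B$.

By the stop removal theorem of \cite{GPS1}, the wrapped category of $\C^N$
stopped at $j(\La)$ is the quotient by this fiber. Its modules are
therefore the sheaves which vanish near $\partial B$, and these form
$\mathcal S(\La)$. The linking disk of $\La$ is a generator because a
compactly supported locally constant sheaf on $\R^N$ is zero.
\end{proof}

\begin{ex}\label{ex:unknot}
The standard sphere $iS^n$ is the image under $j$ of the cosphere $\La$ at
the origin. Here $\mathcal S(\La)$ consists of the sheaves supported at
the origin, and $\mathcal A_\La=\Z$.
\end{ex}

\subsection{The structure theorem}

\begin{mainthm}\label{thm:A}
Let $\La\subset S^*\R^N$ be a $\Pi$-invariant Legendrian homotopy sphere
in general position with $0\notin f(\La)$. Assume that $j(\La)$ is sparse.
Then there are compactly supported $\Pi$-equivariant constructible sheaves
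of spectra $F_0,\dots,F_r$ on $\R^N$ with the following properties.
\begin{enumerate}[i.]
\item $F_0\otimes\Z$ is simple along $\La$, and its (non-equivariant)
endomorphism complex is $\Z$.
\item For $1\le i\le r$ there is an equivariant exact triangle
$F_{i-1}\to F_i\to G_i$, where $G_i$ is a shift of the induced sheaf
$\bS_{B_i}\oplus\bS_{-B_i}$. Here $B_i$ is an open round ball which
contains the origin but is not centered at it, and $\overline{B}_i$ lies
in an open ball centered at the origin on which $F_{i-1}$ is constant.
\item Near the origin $F_r$ is constant with stalk $\bS$.
\end{enumerate}
\end{mainthm}

It follows from i and ii that $F_i\otimes\Z$ is simple along the disjoint
union of $\La$ and the outward conormals of the spheres
$\pm\partial B_1,\dots,\pm\partial B_i$.

\section{Proof of Theorem~\ref{thm:A}}\label{sec:proofA}

\subsection{A rigid sheaf}

\begin{prop}\label{prop:rigid}
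For $\La$ as in Theorem~\ref{thm:A} there is a sheaf
$F\in\mathcal S(\La)$ which is simple along $\La$. It is unique up to
shift and isomorphism, it is constructible, and $\Hom(F,F)=\Z$.
\end{prop}

\begin{proof}
Put $\mathcal A=\mathcal A_\La$. By sparseness, the truncation
$\mathcal A\to H^0(\mathcal A)=\Z$ has fiber $\mathcal I$ concentrated in
degrees $\le 1-n$. Up to isomorphism, $\Z$ is the only
$\mathcal A$-module whose cohomology is $\Z$ in degree $0$. Let $F$ be the
corresponding sheaf. This gives existence and uniqueness. All the objects
of $\mathcal S(\La)$ are constant on the open simplices of one
triangulation, so the stalk functors on $\mathcal S(\La)$ preserve limits
and colimits. They are therefore corepresented by perfect
$\mathcal A$-modules, and the stalks of $F$ are perfect.

Consider the triangle
$\Hom_{\mathcal A}(\Z,\Z)\to\Z\to\Hom_{\mathcal A}(\mathcal I,\Z)$. Its
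last term lies in degrees $\ge n-1$. So in degrees $<n$ the cohomology of
$\Hom(F,F)$ is freely generated by the identity. By \eqref{eq:sato} we
have a triangle
$$\Gamma_c(F^\vee\otimes F)\longrightarrow\Hom(F,F)\longrightarrow
 C^*(\La;\Z),$$
whose second map is then an isomorphism in degrees $<n$. Thus
$\Gamma_c(F^\vee\otimes F)$ lies in degrees $\ge n$. By Verdier duality,
\begin{equation}\label{eq:verdier}
 \Hom(F,F)=\Hom(F^\vee\otimes F,\Z_{\R^N})
 =\Hom\big(\Gamma_c(F^\vee\otimes F),\Z\big)[-N],
\end{equation}
which lies in degrees $\le 2$. As $n>2$, it equals $\Z$.
\end{proof}

\subsection{Lifting to the sphere spectrum}
It is a general principle of deformation theory that objects without
higher self-extensions can be lifted. Obstruction theory for lifts from
$\Z$ to $\bS$ has been used in Floer theory by Porcelli and Smith
\cite{PS}. Here is the statement we need.

\begin{lem}\label{lem:lift}
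Let $\mathcal P$ be a finite poset and let $F$ be a functor from
$\mathcal P$ to perfect complexes with $\Hom(F,F)=\Z$. Then there is
$\widetilde F:\mathcal P\to\Spf$ with $\Z\otimes\widetilde F\cong F$. It
is unique up to isomorphism, and $\Hom(\widetilde F,\widetilde F)=\bS$.
\end{lem}

\begin{proof}
In this proof $\otimes$ is taken over $\bS$, and $k$-connective means that
$\pi_i=0$ for $i<k$. For a complex $C$ put $F(C)=F\otimes_\Z C$. As $F$ is
compact and $\Hom(F,F)=\Z$, the functor $C\mapsto F(C)$ is fully faithful.
Its image consists of those $E$ for which $F(\Hom(F,E))\to E$ is an
isomorphism. Both $F(-)$ and $\Hom(F,-)$ lower connectivity by a bounded
amount. Hence the image is closed under extensions, and under limits of
towers whose layers have connectivity tending to infinity.

Let $C$ be $k$-connective. We claim that the fiber of the multiplication
$\Z\otimes F(C)\to F(C)$ has the form $F(C')$ with $C'$
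$(k+2)$-connective. Indeed, $\pi_0(\Z\otimes\Z)=\Z$ and
$\pi_1(\Z\otimes\Z)=0$. So the Postnikov tower of the bimodule
$\Z\otimes\Z$ exhibits this fiber as the limit of a tower with layers
$F(\pi_i(\Z\otimes\Z)[i]\otimes_\Z C)$, $i\ge2$.

We now construct diagrams of spectra $\dots\to E_1\to E_0=F$ with
splittings $\Z\otimes E_k\cong F\oplus F(C_k)$. Here $C_k$ is
$(k+2)$-connective, and the projection to $F$ is adjoint to $E_k\to E_0$.
For $k=0$ the claim gives an extension of $F$ by $F(C_0)$, which splits
because $\Hom(F,F(C_0))=C_0$ is $2$-connective. Given $E_k$, let $E_{k+1}$
be the fiber of the map $E_k\to F(C_k)$ adjoint to the second projection.
By the claim, $\Z\otimes E_{k+1}$ is the fiber of a map $F\to F(C_k')$
with $C_k'$ $(k+4)$-connective. This map is null, so we can take
$C_{k+1}=C_k'[-1]$.

The connectivity of the maps $E_{k+1}\to E_k$ tends to infinity. Therefore
$\widetilde F=\lim E_k$ is bounded below and
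$\Z\otimes \widetilde F\cong F$. Its values are finite spectra because
their total homology is finitely generated. If $\widetilde F'$ is any
lift, $\Hom(\widetilde F,\widetilde F')$ is a finite spectrum with
homology $\Hom(F,F)=\Z$, hence it is $\bS$. A generator of its $\pi_0$ is
an isomorphism on homology, hence an isomorphism.
\end{proof}

\subsection{Equivariance and the stalk at the origin}
Let $F$ be given by Proposition~\ref{prop:rigid}. Choose a $\Pi$-invariant
triangulation of a large ball for which $F$ is constructible and $0$ is a
vertex. Let $\mathcal P$ be its poset of simplices and let $\widetilde F$
be given by Lemma~\ref{lem:lift}. By uniqueness, $(-1)^*F$ is a shift of
$F$. The shift is zero since $F$ is bounded and non-zero. Therefore
$(-1)^*\widetilde F\cong\widetilde F$. This does not yet make
$\widetilde F$ equivariant, so we first allow twisted coefficients.

Let $\mathcal C$ be the thick subcategory generated by $\widetilde F$, and
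let $\mathcal D$ be the category of exact functors $\mathcal C\to\Spf$.
The group $\Pi$ acts on both. As $\End(\widetilde F)=\bS$, the functor
$a\mapsto |a|=a(\widetilde F)$ is a non-equivariant equivalence
$\mathcal D\to\Spf$. Sending a simplex to the evaluation at that simplex
defines an equivariant functor $\mathrm{ev}:\mathcal P\to\mathcal D$ with
$|\mathrm{ev}|=\widetilde F$. Its value at the origin is an object
$a_0\in\mathcal D^{h\Pi}$. Any $\Pi$-invariant exact functor $\Phi$ on
$\mathcal D$ yields an equivariant sheaf $\Phi\circ\mathrm{ev}$ with stalk
$\Phi(a_0)$ at the origin, and $\Phi$ takes induced objects to induced
objects.

For $a\in\mathcal D^{h\Pi}$, the isomorphism
$(-1)^*\widetilde F\cong\widetilde F$ gives an operator $\tau$ on
$H_*(|a|;\Z)$. It satisfies $\tau^2=\pm1$ because
$\pi_0\End(\widetilde F)=\Z$. A class $x\in\pi_k|a|$ gives, by adjunction,
a map to $a$ from the object of $\mathcal D^{h\Pi}$ induced from a
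$k$-sphere. We say that its cone is obtained from $a$ by \emph{attaching a
free cell}. On $|a|$ this attaches two cells, whose boundaries in homology
are $x$ and $\pm\tau x$.

\begin{lem}\label{lem:cells}
There is a sequence $a_0\to a_1\to\dots\to a_r$ in $\mathcal D^{h\Pi}$,
each step attaching a free cell, such that $|a_r|$ is a shift of $\bS$.
\end{lem}

\begin{proof}
Suppose that $|a_0|$ has cells of dimension at most $d$. By the Hurewicz
theorem we can kill its homology in degrees $<d$, starting from the
bottom, by attaching free cells of dimension at most $d$. We arrive at an
object $a$ whose homology is a finitely generated free abelian group $H$,
placed in degree $d$.

The functor $\Phi_1=|-|\otimes\Z_2$ from $\mathcal D$ to complexes of
$\Z_2$-vector spaces is canonically $\Pi$-invariant. Indeed, its
isomorphism class is invariant and its space of automorphisms is
contractible. Thus $\overline F=F\otimes_\Z\Z_2$ is equivariant, and $\Pi$
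acts on the homology $H/2$ of $\Phi_1(a)$ by $\tau$. Since $\overline F$
is constant near the origin, restriction to the origin is an equivariant
map
$$\Z_2=\Gamma\big(\sHom(\overline F,\overline F)\big)\longrightarrow
 \End(\Phi_1(a_0)).$$
Its fiber is a finite extension of induced complexes, as $\Pi$ permutes
the other simplices freely. So the Tate cohomology of $\Pi$ with
coefficients in $\End(\Phi_1(a_0))$ has dimension one in each degree.
Attaching a free cell changes this endomorphism complex by induced
complexes. Hence the same is true of $\End(H/2)$.

Write $H/2$ as the sum of a free $\Z_2[\Pi]$-module and $s$ trivial
modules. The Tate cohomology of $\End(H/2)$ has dimension $s^2$, so $s=1$.
If $\tau^2=-1$, then $H$ is a free module over the Gaussian integers and
$s=0$. So $\tau^2=1$, and $H$ is a sum of copies of the trivial, the sign
and the regular representations of $\Pi$ over $\Z$. Since $s=1$, all the
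summands but one are regular. We kill the regular summands by attaching
further free cells. The remaining homology is a single copy of $\Z$.
\end{proof}

We can now finish the proof of Theorem~\ref{thm:A}. The functor
$\Phi_2=\Hom_{\mathcal D}(a_r,-)$ is $\Pi$-invariant because
$a_r\in\mathcal D^{h\Pi}$, and it is isomorphic to a shift of $|-|$. So
$F_0=\Phi_2\circ\mathrm{ev}$ is an equivariant sheaf whose underlying
sheaf is a shift of $\widetilde F$. This gives point i.

Suppose that $F_{i-1}$ has been constructed, that it is constant near the
origin, and that its stalk there is equivariantly $\Phi_2(a_{i-1})$.
Choose a ball $B_i$ as in point ii. The $i$-th attaching map is an element
of $\pi_k\Phi_2(a_{i-1})=\pi_k\Gamma(B_i;F_{i-1})$ for some $k$. It gives
a map $\bS_{B_i}[k]\to F_{i-1}$, and by adjunction an equivariant map
$(\bS_{B_i}\oplus\bS_{-B_i})[k]\to F_{i-1}$. Let $F_i$ be its cone. It is
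constant near the origin, with stalk $\Phi_2(a_i)$. Finally,
$\Phi_2(a_r)=\bS$, which is point iii. \qed

\section{Additional tools}\label{sec:tools}

\subsection{Forms on constructible sheaves}\label{sb:forms}
Let $P$ be a compactly supported constructible sheaf on a manifold $Y$.
The symmetric group $\Sigma_2$ acts on
$$\mathcal B_k(P)=\Hom(P\otimes P,\Z_Y[k])$$
by exchanging the factors. A \emph{symmetric form of shift $k$} on $P$ is
a point of $\mathcal B_k(P)^{h\Sigma_2}$, and a \emph{quadratic form} is a
point of $\mathcal B_k(P)_{h\Sigma_2}$. Symmetrization is the first map in
the fiber sequence
\begin{equation}\label{eq:norm}
 \mathcal B_k(P)_{h\Sigma_2}\longrightarrow\mathcal B_k(P)^{h\Sigma_2}
 \longrightarrow\mathcal B_k(P)^{t\Sigma_2}.
\end{equation}
A form on $K$ is \emph{non-degenerate} if the adjoint map
$K\to K^\vee[k]$ is an isomorphism. A \emph{null-cobordism} of such a form
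is a map $X\to K$, together with a null-homotopy of the form on $X$ which
makes $X\to K\to X^\vee[k]$ a fiber sequence. A \emph{cobordism}
$K\leftarrow W\to K'$ is a null-cobordism of $K\oplus(-K')$.

The following facts go back to Ranicki \cite[\S1]{Ran}. For the present
language see \cite[\S2]{CDH1} and \cite[\S2]{CDH2}. They hold for both
kinds of forms, compatibly with symmetrization.

\begin{enumerate}[(F1)]
\item A form $\varphi$ of shift $k-1$ on $P$ has a \emph{boundary}
$\partial(P,\varphi)$. This is a non-degenerate form of shift $k$ on the
cone of $P\to P^\vee[k-1]$, and it has the null-cobordism
$X=P^\vee[k-1]$. Every null-cobordism $X\to K$ arises in this way from a
unique form on the fiber $P$ of $X\to K$.
\item An isometry between non-degenerate forms is split by its adjoint.
It is thus the inclusion of an orthogonal summand, whose complement is the
fiber of the adjoint. The same holds for isometries between cobordisms.
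\item Let $U\to K$ be a map to a non-degenerate form, with a null-homotopy
of the form on $U$. \emph{Algebraic surgery} on these data produces a
cobordism $K\leftarrow W\to K'$ in which $U$ is the fiber of $W\to K'$.
Every cobordism arises in this way.
\end{enumerate}

The difference between the two kinds of forms depends only on global
cohomology:

\begin{lem}\label{lem:tate}
Put $H=\Hom(P,\Z_Y)$. Then
$\mathcal B_0(P)^{t\Sigma_2}\cong(H\otimes H)^{t\Sigma_2}$. In particular:
\begin{enumerate}[i.]
\item If $H=0$, every symmetric form on $P$ has a unique quadratic
refinement.
\item If $H$ is a free abelian group in degree $0$, then
$\pi_1\mathcal B_0(P)^{t\Sigma_2}=0$.
\end{enumerate}
\end{lem}

\begin{proof}
Multiplication gives a natural equivariant map
$H\otimes H\to\mathcal B_0(P)$. It is an isomorphism for
$P=\Z_{\st\sigma}$. After the Tate construction both sides are exact
functors of $P$, since the cross terms are induced. This proves the
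formula. Point i follows from \eqref{eq:norm}, and point ii from
$\widehat H^{-1}(\Sigma_2;\Z)=0$.
\end{proof}

\subsection{The trace form}\label{sb:trace}
Let $F$ be a compactly supported constructible sheaf on an analytic
manifold $Y$ of dimension $n+1$. Put $P=F^\vee\otimes F$ and let
$\tr:P\to\Z_Y$ be the evaluation. There are two symmetric forms of shift
$0$ on $P$. One is $\tr\otimes\tr$. The other is the \emph{trace form}
$$\varphi=(\tr\otimes\tr)\circ(1\otimes\varsigma):
 (F^\vee\otimes F^\vee)\otimes(F\otimes F)\longrightarrow\Z_Y ,$$
where $\varsigma$ is the exchange of the two factors of $F\otimes F$. The
map $\varsigma$ is $\Sigma_2$-equivariant because $\Sigma_2$ is abelian.
For matrices, $\varphi(a,b)=\tr(ab)$.

We have $P^\vee=\sHom(F,F)$, and $\tr$ corresponds to the identity of $F$.
The adjoint of $\varphi$ is the first map in \eqref{eq:sato}.

\begin{lem}\label{lem:boundary}
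Suppose that $F$ is simple along a closed Legendrian $\La$ in general
position. Then $\partial(P,\varphi)$ is the sheaf $f_*\Z_\La$, with the
form given by the cup product and a fundamental class
$z\in H_n(\La;f^*\ori_Y)$.
\end{lem}

\begin{proof}
The underlying sheaf is $f_*\Z_\La$ by \eqref{eq:sato}. Proper base change
and Verdier duality give
$$\pi_i\mathcal B_1(f_*\Z_\La)=H_{n+i}(\La\times_Y\La;\ori_Y).$$
By \eqref{eq:gp} this group is zero for $i>0$, and it is
$H_n(\La;f^*\ori_Y)$ for $i=0$. So \emph{every} symmetric form of shift
$1$ on $f_*\Z_\La$ is given by the cup product and some class $z$. Each
component of $\La$ has a point near whose image $f(\La)$ is a single
embedded sheet. Non-degeneracy there shows that $z$ has multiplicity
$\pm1$ on that component.
\end{proof}

The next lemma is the reason for lifting to the sphere spectrum. The use
of the Tate diagonal to compare symmetric and quadratic forms on spectra
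comes from the work of Weiss and Williams \cite{WW}, see also
\cite[\S4]{CDH1}.

\begin{lem}\label{lem:quadratic}
Suppose that $F=\widetilde F\otimes\Z$ for a compactly supported
constructible sheaf of spectra $\widetilde F$. Then
$\varphi-\tr\otimes\tr$ has a quadratic refinement.
\end{lem}

\begin{proof}
Fix a triangulation and view sheaves as functors on its poset of
simplices, with Tate constructions taken objectwise. Recall that the Tate
diagonal $\Delta_E:E\to(E\otimes E)^{t\Sigma_2}$ is a lax symmetric
monoidal natural transformation on spectra \cite[\S III.1, \S III.3]{NS}.
For a compactly supported constructible sheaf of spectra $E$ we have
$\mathcal B_0(E\otimes\Z)=\Hom(E\otimes E,\Z_Y)$. So $\Delta_E$ gives a
natural map
$$v:\mathcal B_0(E\otimes\Z)^{t\Sigma_2}\longrightarrow
 \Hom\big(E,(\Z^{t\Sigma_2})_Y\big),$$
which sends the class of a symmetric form $b$ to
$b^{t\Sigma_2}\circ\Delta_E$. Both sides are exact in $E$, and $v$ is an
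isomorphism for $E=\bS_{\st\sigma}$. Hence $v$ is always an isomorphism.
By \eqref{eq:norm} it suffices to prove $v(\varphi)=v(\tr\otimes\tr)$ for
$E=\widetilde F^\vee\otimes\widetilde F$.

For any spectrum $Z$ with a $\Sigma_2$-action, the generator $\varsigma$
of $\Sigma_2$ acts on $Z^{t\Sigma_2}$ by a map which is homotopic to the
identity, naturally in $Z$. Indeed, this action is obtained by pulling $Z$
back along the multiplication $\Sigma_2\times\Sigma_2\to\Sigma_2$ and
taking the Tate construction for the first factor. The automorphism
$(g,h)\mapsto(gh,h)$ is the identity on the first factor and on the
quotient by it, and it turns the multiplication into the first projection.
For the first projection the residual action is trivial.

Since $\Delta$ is lax monoidal, $\Delta_E$ is the composition
$$\widetilde F^\vee\otimes\widetilde F\xrightarrow{\Delta\otimes\Delta}
 (\widetilde F^\vee\otimes\widetilde F^\vee)^{t\Sigma_2}\otimes
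 (\widetilde F\otimes\widetilde F)^{t\Sigma_2}\longrightarrow
 (E\otimes E)^{t\Sigma_2}.$$
The second map is natural in the $\Sigma_2$-object
$\widetilde F\otimes\widetilde F$. So it intertwines
$1\otimes\varsigma^{t\Sigma_2}\simeq\mathrm{id}$ with
$(1\otimes\varsigma)^{t\Sigma_2}$. Therefore
$(1\otimes\varsigma)^{t\Sigma_2}\circ\Delta_E\simeq\Delta_E$. Composing
with $(\tr\otimes\tr)^{t\Sigma_2}$ gives the required equality.
\end{proof}

\subsection{The structure invariant}\label{sb:ranicki}
Let $Q=\R P^n$. Consider a PL map $h:M\to Q$ from a closed, possibly
disconnected, PL $n$-manifold with a fundamental class in
$H_n(M;h^*\ori_Q)$. The cup product is a non-degenerate symmetric form of
shift $0$ on $h_*\Z_M$. If $h$ has degree one, the unit
$\Z_Q\to h_*\Z_M$ is an isometry, and we denote its orthogonal complement
by $K(h)$. In the same way, a bordism between maps $h_0$ and $h_1$ of
degree one gives a symmetric cobordism between $K(h_0)$ and $K(h_1)$.

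If $h$ is a homotopy equivalence, then
$\Hom(K(h),\Z_Q)=\Gamma(Q;K(h))=0$. By Lemma~\ref{lem:tate}~i, the form on
$K(h)$ then has a unique quadratic refinement $\psi_h$. For a sheaf $P$ on
$Q$ we write $\Gamma(S^n;P)$ for the sections of its pull-back to the
universal cover.

\begin{thm}[Ranicki]\label{thm:ranicki}
Let $n\ge5$ and let $h:L\to Q$ be a PL map of closed PL manifolds which is
a homotopy equivalence. Suppose that
$(K(h),\psi_h)\cong\partial(P,\psi)$ for a quadratic form $\psi$ of shift
$-1$. Then $\Gamma(S^n;P)$ is a quadratic Poincar\'e complex over
$\Z[\Pi]$ and defines a class $\sigma\in L_{n+1}(\Z[\Pi],w_1(Q))$. The
class of $h$ in the topological structure set of $Q$ is obtained from the
class of the identity by the action of $\pm\sigma$.
\end{thm}

This is contained in the identification of the topological surgery
sequence with the algebraic one \cite[18.3, 18.5]{Ran}. See
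\cite[\S25]{Ran} for the removal of the connectivity conditions and
\cite[Appendix~A]{Ran} for the non-orientable case. To translate, a chain
complex $C$ over $(\Z,Q)$ in the sense of \cite[\S4, \S5]{Ran} corresponds
to the sheaf $P$ whose sections over $\st\alpha$ are dual to
$\bigoplus_{\beta\ge\alpha}C(\beta)$. Ranicki's complex $C\otimes_QC$ is
then $\Hom(P\otimes P,\omega_Q)$, where $\omega_Q$ is the dualizing
complex. His representative of the structure invariant is a quadratic
refinement of the form on $K(h)$, so it is $\psi_h$. The formulation in
terms of sheaves follows Lurie's lectures \cite{Lur}.

\subsection{Signatures}
The signature of a possibly degenerate real symmetric form is that of its
quotient by the radical. It does not change when the form is restricted to
the orthogonal complement of an isotropic subspace. We will use the
following standard consequence.

\begin{lem}\label{lem:sign}
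Let $m$ be even, and let $C'\subset C''\subset C$ be real cochain
complexes with finite dimensional cohomology. Let
$\langle\ ,\ \rangle:C\otimes C\to\R[-2m]$ be a graded symmetric chain map
with $\langle C',C''\rangle=0$. Suppose that the induced pairing of
$H^*(C')$ with $H^*(C/C'')$ is perfect. Then $H^m(C)$ and $H^m(C''/C')$
have the same signature.
\end{lem}

\begin{proof}
We compare both with $H^m(C'')$. Its image in $H^m(C)$ is the kernel of
the map to $H^m(C/C'')$. By perfectness, this kernel is the orthogonal
complement of the image of $H^m(C')$, which is isotropic.

Its image in $H^m(C''/C')$ is the kernel of the connecting map to
$H^{m+1}(C')$. We have $\langle x,dc\rangle=\pm\langle dx,c\rangle$. So,
by perfectness again, this kernel is the orthogonal complement of the
classes $[dc]$ with $c\in C^{m-1}$ and $dc\in C''$. These classes also
form an isotropic subspace.
\end{proof}

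\section{Proofs of the main theorems}\label{sec:proofs}

\subsection{Proof of Theorem~\ref{thm:sparse}}
Let $\La$ be a Legendrian lift of $L$ and put
$\La_\theta=e^{i\theta}\La$. By \eqref{eq:lift} the $\La_\theta$,
$\theta\in\R/\pi\Z$, form a positive loop of pairwise disjoint
Legendrians. In particular $\La$ is a swappable stop in the sense of
Sylvan \cite{Syl} and Kuo--Li \cite{KL}, and our computation follows their
picture of wrapping once around such a stop.

The union $\widehat L$ of the $\La_\theta$ is a proper closed submanifold
of $S^{2n+1}$. We move it into the image of $j$ by a hyperbolic
one-parameter subgroup of $PU(N,1)$ whose repelling point is not in
$\widehat L$. This does not affect $HW^*(\La)$. So we may regard the
$\La_\theta$ as Legendrians in $S^*\R^N$. After a further small contact
isotopy $\La=\La_0$ is in general position. Choose a contact form which
agrees near $\widehat L$ with the transported standard form of
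$S^{2n+1}$. Its Reeb flow $R_\theta$ takes $\La$ to $\La_\theta$. Fix
$p\in\La$ such that $f(\La)$ is a single embedded sheet near $f(p)$. By
Proposition~\ref{prop:gps} we have to compute
$\mathcal A_\La=\mu_p(\mathsf D_\La)$.

\medskip\noindent\emph{Step 1: a model for $\mathsf D_\La$.}
Since $\La$ is $2$-connected, microsheaves on $\La$ are the same as local
systems of complexes \cite[Part~10]{Gui}. We normalize this identification
so that $\mu_p$ is the stalk at $p$. This stalk is corepresented by the
local system $\ell$ with fiber $\Omega=C_{-*}(\Omega_p\La)$. Notice that
$H^0(\Omega)=\Z$ and that the rest of $H^*(\Omega)$ lies in degrees
$\le1-n$.

We apply Guillermou's doubling construction \cite[Part~11]{Gui} to $\ell$,
in the form given by Kuo and Li \cite[\S4]{KL}. For small $\epsilon>0$ it
gives a compactly supported sheaf $W$ with
$\SSi(W)\subset\La_{-\epsilon}\cup\La_\epsilon$ and the following two
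properties. First, its microlocalizations along $\La_{-\epsilon}$ and
$\La_\epsilon$ are the transports of $\ell$ by $R_{-\epsilon}$ and of
$\ell[-1]$ by $R_\epsilon$. Second, $\Hom(W,F)=\mu_p(F)$, naturally for
all $F$ with $\SSi(F)\subset\La$.

Now choose a non-negative contact Hamiltonian which depends on
$s\in[0,\infty)$, which is compactly supported in the complement of $\La$
for bounded $s$, and whose restriction to $\widehat L$ depends only on $s$
and $\theta$. We can arrange that its flow takes $\La_\epsilon$ to
$\La_{a(s)}$ and $\La_{-\epsilon}=\La_{\pi-\epsilon}$ to $\La_{b(s)}$,
where $a(s)<b(s)<\pi$ and $a(s)\to\pi$. Let $W_s$ be the sheaves obtained
from $W$ by this isotopy \cite{GKS}. The continuation maps
$W_s\to W_{s'}$, $s\le s'$, induce isomorphisms on $\Hom(-,F)$ whenever
$\SSi(F)\subset\La$ \cite{Kuo}. The microsupport at infinity of
$W_\infty=\operatorname{colim}W_s$ lies in the closure of
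$\bigcup_{s\geq s_0}\SSi(W_s)$ for every $s_0$, hence in $\La$. The $W_s$
all vanish outside a fixed compact set. Therefore
$W_\infty=\mathsf D_\La$.

\medskip\noindent\emph{Step 2: its microstalk.}
Let $I$ be a short closed segment through $f(p)$, transverse to $f(\La)$,
and let $x$ be its endpoint on the side where the covector $p$ is
negative. The functor which sends $F$ to the fiber of $\Gamma(I;F)\to F_x$
commutes with colimits and agrees with $\mu_p$ on $\mathcal S(\La)$. For
large $s$, each of $f(\La_{a(s)})$ and $f(\La_{b(s)})$ crosses $I$ once,
transversally, at an interior point, and with the same co-orientation as
$f(\La)$. So the value of our functor on $W_s$ is eventually constant. It
is an extension of the microstalks of $W_s$ at these two crossings.

The component $\La_{b(s)}$ has stayed close to $\La$, so its microstalk is
$\Omega$. The component $\La_{a(s)}$ has gone once around the loop. By
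\cite[\S7.5]{KS}, applied to the Legendrian trace of the isotopy, its
microstalk is $\Omega[\kappa\nu-1]$. Here $\kappa=\pm1$ is a universal
sign and $\nu$ is the Maslov index of the following loop of tangent
planes: go inside $\La$ from $p$ to $-p$, and return along
$\theta\mapsto -e^{i\theta}p\in\La_\theta$, $0\le\theta\le\pi$.

As $S^*\R^N$ and $S^{2n+1}$ are simply connected, we may compute $\nu$ in
the original position, using the tangent planes of the Lagrangian cones
over the $\La_\theta$ in $\C^N$. The tangent planes at $p$ and $-p$
coincide, so each of the two parts of the loop is a closed loop in the
Lagrangian Grassmannian. Twice the first one is the Gauss image of a loop
in $\La$, so its index is $0$. The second one is the rotation by
$e^{i\theta}$, $0\le\theta\le\pi$, which has index $N$. Hence
$$\mathcal A_\La\ \text{ is an extension of }\ \Omega\ \text{ and }\
 \Omega[\kappa N-1].$$

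This applies in particular to $L=\R P^n$, where $\mathcal A_\La=\Z$ by
Example~\ref{ex:unknot}. If $\kappa$ were $-1$, the extension would have
cohomology in degree $N+1$. So $\kappa=1$. For a general $L$ the second
term is then $\Omega[n]$, which lies in degrees $\le-n$. Thus
$H^k(\mathcal A_\La)=H^k(\Omega)$ for $k>1-n$, and $\La$ is sparse. \qed

\subsection{Proof of Theorem~\ref{thm:leg}}
After a generic unitary transformation $\La$ is disjoint from $\R^N$, so
we can regard it as a $\Pi$-invariant Legendrian in $S^*\R^N$. After a
small equivariant isotopy we have $0\notin f(\La)$, and $L=\La/\Pi$ is a
Legendrian in general position over
$$Y=(\R^N\setminus0)/\Pi .$$
Let $F_0,\dots,F_r$ be given by Theorem~\ref{thm:A}. Choose $\epsilon>0$
such that $F_r$ is constant on $\{|q|<2\epsilon\}$, and identify
$Q=\R P^n$ with $\{|q|=\epsilon\}/\Pi$. Restrict $F_r$ to
$\{|q|>\epsilon\}$ and extend it by zero. The result descends to a
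compactly supported constructible sheaf of spectra $\widetilde E$ on $Y$.

The sheaf $E=\widetilde E\otimes\Z$ is simple along a Legendrian
$M\sqcup Q$. Here $Q$ stands for one of the two conormals of $Q\subset Y$,
and
$$M=L\sqcup S^n\sqcup\dots\sqcup S^n,$$
with one sphere for each ball $B_i$. This Legendrian is in general
position: its components have disjoint images in $Y$, and $\partial B_i$
is transverse to $-\partial B_i$.

Choose subanalytic triangulations for which $\widetilde E$ is
constructible and the finite map $f:M\sqcup Q\to Y$ is simplicial
\cite{Har}. By \cite{SY} we may then regard $M$ as a PL manifold and $Y$
as the PL manifold $Q\times\R$, with $Q=Q\times0$. Let $\rho:Y\to Q$ be
the projection and put $h_0=\rho\circ f:M\to Q$.

\medskip\noindent\emph{Step 1: $h_0$ has degree one, and the form on
$K(h_0)$ has a null-cobordant quadratic refinement.}
Put $P=\rho_!(E^\vee\otimes E)$. Since $\rho_!\Z_Y=\Z_Q[-1]$, the trace
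form pushes forward to a symmetric form $\varphi$ of shift $-1$ on $P$,
and $\tr$ pushes forward to a map $t:P\to\Z_Q[-1]$. By Verdier duality,
$\rho_!$ commutes with taking boundaries. So Lemma~\ref{lem:boundary}
gives
$$\partial(P,\varphi)=(h_0)_*\Z_M\oplus\Z_Q ,$$
with the forms defined by fundamental classes of $M$ and $Q$. Replacing
$\varphi$ by $-\varphi$ if necessary, we may assume that the form on the
second summand is $-1$.

The null-cobordism of (F1) is $X=P^\vee[-1]=\rho_*\sHom(E,E)$. The
identity of $E$ is a map $u:\Z_Q\to X$ which is dual to $t$, and which
restricts to the unit on both summands of the boundary. The form vanishes
on $X$, and its value on the sum of the units is $\deg(h_0)-1$. Therefore
$\deg(h_0)=1$.

The spectrum $\mathcal B_0(\Z_Q)^{h\Sigma_2}$ has no positive homotopy
groups. So $u$ defines an isometry from the identity cobordism
$\Z_Q\leftarrow\Z_Q\to\Z_Q$ to the cobordism
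$(h_0)_*\Z_M\leftarrow X\to\Z_Q$. By (F2) its orthogonal complement is a
null-cobordism $X^\perp\to K(h_0)$. On $P$ the adjoint of this isometry is
the dual of $u$, namely $t$. In terms of (F1) this says that
$$K(h_0)=\partial(P^\perp,\varphi|_{P^\perp}),
 \qquad\text{where }P^\perp\text{ is the fiber of }t .$$

The push-forward of $\tr\otimes\tr$ is pulled back along $t$ from a form
on $\Z_Q[-1]$, so it vanishes on $P^\perp$. Quadratic forms can be pushed
forward and restricted. Hence Lemma~\ref{lem:quadratic} shows that
$\varphi|_{P^\perp}$ has a quadratic refinement $\psi$. Its boundary
$\psi_0$ is a quadratic refinement of the form on $K(h_0)$, and $X^\perp$
is a quadratic null-cobordism of it.

\medskip\noindent\emph{Step 2: removing the spheres.}
Attach $r$ one-handles to $M\times[0,1]$ along $M\times1$, joining each
sphere to $L$. We can do this so that the fundamental class extends.
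Extend $h_0$ over the handles using paths in $Q$. We obtain a PL bordism
$g:V\to Q$ from $h_0$ to a map of degree one
$$h:L\#S^n\#\dots\#S^n=L\longrightarrow Q .$$
The map $h_0|_L$ is covered by an equivariant map $\La\to S^n$, so $h$ is
an isomorphism on $\pi_1$. On the universal covers $h$ is a map of degree
$\pm1$ between homotopy spheres. Thus $h$ is a homotopy equivalence.

By (F3), the symmetric cobordism $K(h_0)\leftarrow W\to K(h)$ defined by
$g$ comes from a surgery on a map $U\to K(h_0)$. Here $U$ is the fiber of
$g_*\Z_V\to h_*\Z_L$. The bordism $V$ is built on $L$ by attaching $r$
handles of index $n$, so
$$\Hom(U,\Z_Q)=C_{-*}(V,L;g^*\ori_Q)[-n]=\Z^r ,$$
placed in degree $0$. By \eqref{eq:norm}, the obstruction to lifting the
null-homotopy of the symmetric form on $U$ to a null-homotopy of
$\psi_0|_U$ lies in $\pi_1\mathcal B_0(U)^{t\Sigma_2}$. This group is zero
by Lemma~\ref{lem:tate}~ii. So $W$ refines to a quadratic cobordism from
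$(K(h_0),\psi_0)$ to some quadratic refinement of $K(h)$. By uniqueness,
that refinement is $\psi_h$.

Gluing $W$ to $X^\perp$ gives a quadratic null-cobordism of
$(K(h),\psi_h)$. By (F1) we get
$(K(h),\psi_h)=\partial(\widehat P,\widehat\psi)$, together with an exact
triangle
\begin{equation}\label{eq:glue}
 P^\perp\longrightarrow\widehat P\longrightarrow U
\end{equation}
whose first map is an isometry. By Theorem~\ref{thm:ranicki}, $h$ is
obtained from the identity of $Q$ by the action of $\pm\sigma$, where
$\sigma\in L_{n+1}(\Z[\Pi],w_1(Q))$ is the class of
$\Gamma(S^n;\widehat P)$.

These groups are computed in \cite[Theorem~13A.1]{Wal}. For $n$ even the
group is zero. For $n\equiv1\pmod4$ it comes from $L_{n+1}(\Z)$, which
acts trivially on the topological structure set. In both cases $h$ is
homotopic to a homeomorphism.

\medskip\noindent\emph{Step 3: the case $n\equiv3\pmod4$.}
Put $m=N/2$, so that $m$ is even and $4\le m\le n-3$. Now $\sigma$ lies in
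$\Z\oplus\Z$. It is detected by the signatures of the two eigenspaces of
$\Pi$ in $H^m(S^n;\widehat P)\otimes\R$. We call this pair of numbers the
$\Pi$-signature, and we have to show that it is zero. From now on all
sheaves are tensored with $\R$.

For sheaves $A$ and $A'$ on $\R^N$ put
$C(A,A')=\Gamma_c(\R^N;A^\vee\otimes A')$. There are equivariant
isometries
$$\Gamma(S^n;\widehat P)\longleftarrow\Gamma(S^n;P^\perp)\longrightarrow
 \Gamma(S^n;P)=\Gamma_c\big(\{|q|>\epsilon\};F_r^\vee\otimes F_r\big)
 \longrightarrow C(F_r,F_r),$$
where the last complex carries the trace form, up to sign. By
\eqref{eq:glue} the cone of the first map lies in degree $n$. The cone of
the second one is $C^*(S^n;\R)[-1]$. By Theorem~\ref{thm:A}~iii the cone
of the third one is $\R$, in degree $0$. So all three maps are
isomorphisms on $H^m$, and we may work with $C(F_r,F_r)$.

Over $\R$ we may use strict equivariant chain models and symmetrize the
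pairings. The triangle $F_{i-1}\to F_i\to G_i$ gives a filtration
$C'\subset C''\subset C(F_i,F_i)$ with
\begin{gather*}
 C'=C(G_i,F_{i-1}),\qquad C(F_i,F_i)/C''=C(F_{i-1},G_i),\\
 C''/C'=C(F_{i-1},F_{i-1})\oplus C(G_i,G_i).
\end{gather*}
In terms of $2\times2$ block matrices, $C''$ consists of the triangular
matrices and $C'$ of the strictly triangular ones. So
$\langle C',C''\rangle=0$, and the form on $C''/C'$ is the orthogonal sum
of the two trace forms. The microsupports at infinity of $F_{i-1}$ and
$G_i$ are disjoint. By \eqref{eq:sato} and Verdier duality, the pairing of
$C(G_i,F_{i-1})$ with $C(F_{i-1},G_i)$ is therefore perfect. We apply
Lemma~\ref{lem:sign} to both eigenspaces, for each $i$. It follows that
the $\Pi$-signature of $C(F_r,F_r)$ is the sum of those of $C(F_0,F_0)$
and of the $C(G_i,G_i)$.

None of these complexes has cohomology in degree $m$. By
Theorem~\ref{thm:A}~i and \eqref{eq:verdier} we have
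$C(F_0,F_0)=\R[-N]$. The complex $C(G_i,G_i)$ is the sum of two copies of
$\Gamma_c(B_i;\R)=\R[-N]$ and two copies of
$\Gamma_c(\overline B_i\cap(-B_i);\R)$. The latter vanishes, because
$\overline B_i\cap(-B_i)$ is homeomorphic to a closed half-space.
Therefore $\sigma=0$, and $h$ is homotopic to a homeomorphism in this case
too. \qed

\subsection{Proof of Theorem~\ref{thm:main}}\label{sb:pf-main}
For $n\ge5$ let $\La$ be a Legendrian lift of $L$, as in
\S\ref{sb:lift}. It is sparse by Theorem~\ref{thm:sparse}, so $L=\La/\Pi$
is homeomorphic to $\R P^n$ by Theorem~\ref{thm:leg}.

For $n\le4$ we use only that $L$ is a smooth manifold homotopy equivalent
to $\R P^n$ \cite{KoS}. For $n\le2$ the claim is classical, and for $n=3$
it is \cite[Corollary~3]{KoS}. For $n=4$ there are two topological
manifolds in the homotopy type of $\R P^4$. The non-standard one has
non-zero Kirby--Siebenmann invariant \cite{HKT}, so it is not smoothable.
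\qed

\section{Open questions}\label{sec:open}

In \S\ref{sec:tools} the sphere spectrum served only to produce a
quadratic refinement over $\Z$, and quadratic forms over $\Z$ see only the
topological structure set. The sheaves of Theorem~\ref{thm:A} contain more
information than we have used. Theorem~\ref{thm:main} leaves finitely many
possible diffeomorphism types for $L$ in each dimension $n\neq4$.

\begin{qst}
Does the self-duality of these sheaves over $\bS$ force $L$ to be PL
homeomorphic, or even diffeomorphic, to $\R P^n$?
\end{qst}

The group $\Pi$ entered the proof of Theorem~\ref{thm:leg} through the
classification of its lattices and the computation of its $K$-groups and
$L$-groups. For a larger group one would also have to control Whitehead
torsion.

\begin{qst}
Let $G\subset O(n+1)$ be a finite group acting freely on $S^n$, and let
$\La\subset S^{2n+1}$ be a $G$-invariant sparse Legendrian homotopy
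sphere. Is $\La/G$ homeomorphic to a linear space form?
\end{qst}

\end{document}
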